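# Hyperpolar actions, symmetric spaces and nonnegative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an irreducible hyperpolar action on a closed simply connected manifold is a quotient of a hyperpolar action on a symmetric space, unless its type is $\tilde A_1$ or $\tilde C_2$. No curvature assumption is needed. In type $\tilde C_2$ we give nonnegatively curved examples that are not even homotopy equivalent to biquotients. Consequently the Fang–Grove–Thorbergsson conjecture on nonnegatively curved polar manifolds is true in cohomogeneity at least three and false in cohomogeneity two. The examples rest on the fact, also proved here, that every Clifford–Stiefel manifold admits nonnegative sectional curvature.

## 1. Introduction

Let a compact connected Lie group $G$ act isometrically on a closed simply connected Riemannian manifold $M$. The action is *polar* if it has a *section*, that is, a complete immersed submanifold meeting all orbits, always orthogonally. It is *hyperpolar* if the section is flat. A *chamber* is the closure of a component of the regular part of a section. The action is *primitive* if the isotropy groups along a chamber generate $G$.

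The orbit space of a hyperpolar action is a product of Euclidean Coxeter simplices. We call the action *irreducible* if the orbit space is a single simplex. Its *type* is then the affine Coxeter diagram of that simplex.

Podestà and Thorbergsson [PT] constructed many polar, non-hyperpolar actions on inhomogeneous Kähler manifolds. They also showed that polar actions on quadrics are hyperpolar. The latter result now holds for all irreducible compact symmetric spaces of higher rank [KL], even for foliations [Ly, Wi]. We study the converse question: does a flat section force an action to come from a symmetric space? This is the main open case of the following conjecture.

**Conjecture** (Fang–Grove–Thorbergsson [FGT]; see also [FG]). *An irreducible polar action on a simply connected nonnegatively curved compact manifold is equivariantly diffeomorphic to a quotient of a polar action on a symmetric space.*

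**Previous results.** Fang and Grove [FG] reduced the problem to spherical and flat sections. Primitive actions with spherical sections of dimension at least three are classified in [FGT]. For flat sections, Grove and Ziller [GZ] proved that $M$ is rationally elliptic and asked whether it admits nonnegative curvature. An approach to the flat case through buildings was announced in [Fa]; I know of no published proof.

Call an action *standard* if $M$ is equivariantly diffeomorphic to $G\times_QS$, where

- $Q$ is a compact connected group acting hyperpolarly on a compact symmetric space $S$;
- $Q$ acts on $G$ through a homomorphism $\rho:Q\to G$ whose kernel acts freely on $S$.

A standard action is the quotient of the hyperpolar $G\times Q$-action on the symmetric space $G\times S$ by the freely acting normal subgroup $Q$.

**Theorem A.** *Every irreducible hyperpolar action of type other than $\tilde A_1$ and $\tilde C_2$ is standard. In particular, $M$ is a biquotient and has an invariant hyperpolar metric of nonnegative sectional curvature.*

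Type $\tilde A_1$ is cohomogeneity one, where the conclusion is known to fail [GVWZ]. It also fails in the only other excluded type. For $p,q\ge2$ put
$$M_{p,q}=\{(A,B)\in\mathbb H^{p\times2}\oplus\mathbb H^{q\times2}:\ |A|^2+|B|^2=1,\ \ A^*A-B^*B\in\mathbb R\cdot 1\}.$$
The group $\mathrm{Sp}(p)\times\mathrm{Sp}(q)\times\mathrm{Sp}(2)$ acts by $(a,b,c)(A,B)=(aAc^{-1},bBc^{-1})$.

**Theorem B.** *The closed simply connected manifold $M_{p,q}$ has an invariant metric of nonnegative sectional curvature for which this action is hyperpolar, primitive, and irreducible of type $\tilde C_2$. If $p+q\ge18$, $3\mid p+q$ and $3\nmid p$, then $M_{p,q}$ is not homotopy equivalent to a biquotient. In particular, it is not homotopy equivalent to a quotient of a symmetric space by a free proper isometric action.*

Following the discussion in [FGT, FG], read "irreducible" in the conjecture as "primitive, with orbit space a simplex".

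**Corollary.** *The conjecture is true in cohomogeneity at least three and false in cohomogeneity two.*

Indeed, by [FG, Theorems A and C] the section is flat or has an invariant round metric. In the first case Theorem A applies. In the second, the round metric extends to a polar metric [Me], and [FGT] applies. Theorem B gives the counterexamples.

A *Clifford system* consists of symmetric operators $P_0,\dots,P_m$ on $\mathbb R^{2l}$ with $P_iP_j+P_jP_i=2\delta_{ij}$. For $1\le m\le l-2$, its *Clifford–Stiefel manifold* is
$$M_+=\{x\in S^{2l-1}:\langle P_ix,x\rangle=0\text{ for all }i\}.$$
It is an $S^{l-m-1}$-bundle over $S^{l-1}$, and a focal manifold of the isoparametric family of Ferus, Karcher and Münzner [FKM].

**Theorem C.** *Every Clifford–Stiefel manifold has a metric of nonnegative sectional curvature, invariant under all orthogonal maps normalizing $\operatorname{span}(P_0,\dots,P_m)$.*

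This was known when $M_+$ is diffeomorphic to a homogeneous space, and for $m=3$ by Qian, Tang and Yan [QTY]. They also treated the other focal manifold $M_-$. The hypersurfaces of the family are diffeomorphic to $M_+\times S^m$. By the classification completed in [Chi], it follows that *all closed isoparametric hypersurfaces in spheres, and their focal manifolds, admit nonnegative curvature.*

For Theorem A we assemble the slice representations into an affine Kac–Moody algebra, and then show that $G$ sees only finitely many values of a loop. This reverses the passage from hyperpolar actions on symmetric spaces to loop groups in [HPTT]. The use of rank three faces is modelled on Tits' local approach to buildings.

## 2. Proof of Theorem C

Write $\kappa(X,Y)=\langle R(X,Y)Y,X\rangle$ for the induced metric of $M_+$. Let $\mathcal P$ be the span of the $P_i$, with the $P_i$ as orthonormal basis. Every orthonormal basis of $\mathcal P$ is a Clifford system.

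**Lemma 1.** *For $X,Y\in T_xM_+$ there are orthonormal $P,P'\in\mathcal P$ with $\kappa(X,Y)\ge-\langle PP'X,Y\rangle^2$.*

*Proof.* We may assume $X,Y$ orthonormal. The vectors $x,P_0x,\dots,P_mx$ form an orthonormal normal frame in $\mathbb R^{2l}$. Extend the inner product complex bilinearly, and put $w=(X+iY)/\sqrt2$. The Gauss equation gives
$$\kappa(X,Y)=1+\sum_j\big(\langle P_jX,X\rangle\langle P_jY,Y\rangle-\langle P_jX,Y\rangle^2\big)\ \ge\ 1-\sum_j|\langle P_jw,w\rangle|^2.$$
The real linear map $\mathcal P\to\mathbb C$, $P\mapsto\langle Pw,w\rangle$, has rank at most two. After an orthogonal change of basis it kills $P_2,\dots,P_m$.

Now $Z=P_0P_1$ is an orthogonal complex structure. Put $s=\langle ZX,Y\rangle$, and write $w=w_++w_-$ with $Zw_\pm=\pm iw_\pm$. The Hermitian norms are $|w_\pm|^2=(1\mp s)/2$.

The eigenspaces of $Z$ are isotropic, $P_0$ interchanges them, and $P_1=P_0Z$. With $c_\pm=\langle P_0w_\pm,w_\pm\rangle$ we therefore have
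$$\langle P_0w,w\rangle=c_++c_-,\qquad \langle P_1w,w\rangle=i(c_+-c_-).$$
Since $|c_\pm|\le|w_\pm|^2$, we obtain $\kappa(X,Y)\ge1-2|c_+|^2-2|c_-|^2\ge-s^2$. ∎

The products $P_iP_j$, $i<j$, span the Lie algebra of a compact connected group $K$, the image of $\mathrm{Spin}(m+1)$. This group preserves $M_+$. Give it the bi-invariant metric $-\frac1{4l}\operatorname{tr}(UW)$, so that $|PP'|^2=\frac12$ for orthonormal $P,P'$.

We use the Cheeger deformation [Ch], namely the metric on $M_+$ for which
$$M_+\times K\to M_+,\qquad(x,k)\mapsto k^{-1}x$$
is a Riemannian submersion from the product metric. It has the stated invariance.

Let $\bar X=(X,U)$ and $\bar Y=(Y,W)$ be horizontal at $(x,1)$. Choose $Z=PP'$ by Lemma 1, and put $s=\langle ZX,Y\rangle$. The vertical Killing field $\bar Z=(Zx,Zk)$ has $|\bar Z|^2=\frac32$. The O'Neill tensor satisfies
$$\langle A_{\bar X}\bar Y,\bar Z\rangle=-\langle\nabla_{\bar X}\bar Z,\bar Y\rangle=-(s+b),\qquad b=\pm\tfrac12\langle[U,W],Z\rangle.$$
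By Cauchy–Schwarz, $\frac14|[U,W]|^2\ge2b^2$ and $3|A_{\bar X}\bar Y|^2\ge2(s+b)^2$. By O'Neill's formula, the unnormalized curvature of the projected plane is
$$\kappa(X,Y)+\tfrac14|[U,W]|^2+3|A_{\bar X}\bar Y|^2\ \ge\ -s^2+2b^2+2(s+b)^2=(s+2b)^2\ge0.$$
This proves Theorem C. ∎

## 3. Proof of Theorem B

Put $n=p+q$. For a traceless Hermitian $2\times2$ quaternionic matrix $T$, let $P_T(A,B)=(AT,-BT)$. These operators span a Clifford system with $m=4$, $l=4n$ and $M_+=M_{p,q}$. The group $K$ of §2 is the factor $\mathrm{Sp}(2)$. So $M_{p,q}$ is an $S^{4n-5}$-bundle over $S^{4n-1}$, and Theorem C gives it an invariant metric of nonnegative curvature.

### The section

Padding matrices with zero rows, consider the flat torus
$$\Sigma=\Big\{\tfrac1{\sqrt2}\big(\operatorname{diag}(\cos t_1,\cos t_2),\ \operatorname{diag}(\sin t_2,\sin t_1)\big)\Big\}\subset M_{p,q}.$$
Given $(A,B)$, use $\mathrm{Sp}(2)$ to diagonalize $A^*A$, and hence $B^*B$. Then use $\mathrm{Sp}(p)\times\mathrm{Sp}(q)$ to make $A$ and $B$ real diagonal. The equations become $a_1^2+b_2^2=a_2^2+b_1^2=\frac12$, so $\Sigma$ meets every orbit.

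Skew-Hermitian matrices have imaginary diagonal entries. Hence $\Sigma$ is orthogonal to the orbits in the induced metric. A Cheeger deformation does not change inner products with vectors normal to the $K$-orbits, so $\Sigma$ remains a flat section.

Orbits are classified by the eigenvalues of $A^*A$. The orbit space is therefore the triangle $0\le t_1\le t_2\le\pi/2$, of type $\tilde C_2$. The isotropy group at $(0,0)$ contains $\mathrm{Sp}(q)$ and projects onto $\mathrm{Sp}(2)$. The one at $(\pi/2,\pi/2)$ contains $\mathrm{Sp}(p)$. So the action is primitive.

### The topology

Cohomology has coefficients in $\mathbb F_3$, and $\mathscr P^1$ is the Steenrod power. The cohomology of $M_{p,q}$ is an exterior algebra on classes $u,v$ of degrees $4n-5$ and $4n-1$. For related computations see [Wa, QTY].

**Lemma 2.** *If $3\nmid p-q$, then $\mathscr P^1u\ne0$.*

*Proof.* By [FKM], $S^{8n-1}\setminus M_+$ deformation retracts onto $M_-$. This is the sphere bundle of the bundle $\xi\to S^4$ whose fibre over a unit element $P_T\in\mathcal P$ is its $+1$ eigenspace. Here $\xi=p\gamma\oplus q\gamma^\perp$, where $\gamma$ is the tautological bundle of $\mathbb HP^1$. So $p_1(\xi)$ is $\pm2(p-q)$ times a generator.

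Write $\xi=\xi'\oplus\mathbb R$. Collapsing a section of $M_-$ gives the Thom space of $\xi'$. Its Thom class satisfies Wu's formula $\mathscr P^1\tau=p_1(\xi)\tau$. Thus $\mathscr P^1:H^{4n-1}(M_-)\to H^{4n+3}(M_-)$ is nonzero. Spanier–Whitehead duality in $S^{8n-1}$ identifies this map, up to sign, with the transpose of $\mathscr P^1:H^{4n-5}(M_+)\to H^{4n-1}(M_+)$. ∎

**Lemma 3.** *Let $n\ge18$ and $3\mid n$. Let $L\to\Gamma\to N$ be a principal bundle with Lie structure group, where $\Gamma$ is a connected Lie group and $N\simeq M_{p,q}$. Then $\mathscr P^1u=0$.*

*Proof.* Since $N$ is 2-connected, we may pass to universal covers and assume $L$ and $\Gamma$ simply connected. Each is then homotopy equivalent to a product of compact simple groups. We use the following facts [MT].

- The cohomology of an exceptional factor is generated in degrees at most $47$. Apart from graded commutativity, the only relations are the vanishing of the cubes of generators of degrees $8$ and $20$.
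- The cohomology of a classical factor is exterior on universally transgressive odd classes. It is also generated by pullbacks of the standard classes $x_{2k-1}$ of a unitary group and of fundamental classes of spheres. One has $\mathscr P^1x_{2k-1}=(k-1)x_{2k+3}$.

As $4n-5>47$ and $3\mid2n-3$, these facts and the Cartan formula show that $\mathscr P^1H^{4n-5}(\Gamma)$ consists of decomposable classes.

Now consider the spectral sequence of the bundle. Generators of $H^*(L)$ from exceptional factors survive because $N$ is $(4n-6)$-connected. The transgressive generators of degree at most $4n-1$ survive because $H^j(N)=0$ for even $j$ with $0<j\le4n$. The lifts of these generators to $\Gamma$ satisfy the cubic relations, because $60<4n-5$.

Hence $H^*(\Gamma)\cong H^*(N)\otimes H^*(L)$ as algebras through degree $4n-1$. In particular, $v$ pulls back to an indecomposable class. Since $\mathscr P^1u$ is a multiple of $v$ and pulls back to a decomposable class, it vanishes. ∎

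A simply connected biquotient is the base of such a bundle. So is a simply connected quotient of a symmetric space by a free proper isometric action. If $3\mid n$ and $3\nmid p$, then $3\nmid p-q$. Lemmas 2 and 3 now prove Theorem B. ∎

## 4. Theorem A: the local data

From now on the action is as in Theorem A, with cohomogeneity $r\ge2$. We use three standard facts.

**(F1)** [AT, GZ] There are no exceptional orbits, and a chamber $C$ maps isometrically onto $M/G$. Let $I$ be the set of its $r+1$ facets, identified with the nodes of the Coxeter diagram. For $J\subsetneq I$, let $G_J$ be the isotropy group of the open face lying in exactly the facets in $J$. Put $H=G_\emptyset$.

The slice representation of $G_J$ is the sum of a trivial representation and a polar representation $V_J$ of cohomogeneity $|J|$. The principal orbit $F_J=G_J/H$ of $V_J$ is connected. By [GZ, Theorem A], the chamber, its isotropy groups and their slice representations determine $M$ up to equivariant diffeomorphism.

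**(F2)** The group $H$ is generated by its normal subgroups $H\cap G_i^0$.

Indeed, the regular part of $M$ is $G/H\times\operatorname{int}C$. The facet strata have normal spheres $G_i/H$, and all other strata have codimension at least four. Since $\pi_1M=0$, the groups $\pi_1(G_i/H)$ normally generate $\pi_1(G/H)$. Now map onto $\pi_0H$.

**(F3)** [Da, EH] The space $V_J$ splits as a sum, and $F_J$ as a product, according to the connected components of $J$. Suppose $J$ is connected and $|J|\ge2$. Then there is a simple noncompact Lie algebra $\mathfrak l_J=\mathfrak k_J\oplus\mathfrak p_J$, with Cartan involution $\theta$, such that $V_J\cong\mathfrak p_J$ and $\mathfrak k_J$ is the largest subalgebra of $\mathfrak{so}(V_J)$ tangent to the $G_J$-orbits. The bracket on $\mathfrak p_J$ is unique up to scale.

Thus $F_J$ is the full real flag manifold of $\mathfrak l_J$, and $\mathfrak l_J$ is canonically an algebra of vector fields on $F_J$. The base point determines simple restricted roots $\alpha_j$, $j\in J$, with root spaces $\mathfrak n_{\pm j}$. We grade $\mathfrak l_J$ by height.

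Slice representations of $\mathfrak p_J$ are the isotropy representations of its Levi subalgebras. Hence, for connected $J'\subset J$ with $|J'|\ge2$, the subalgebra generated by the $\mathfrak n_{\pm j}$, $j\in J'$, restricts isomorphically onto $\mathfrak l_{J'}$ on $F_{J'}$. Since simple root spaces generate the positive part, $\mathfrak g_J$ is generated by the $\mathfrak g_j$, $j\in J$. This last statement holds for all nonempty $J\subsetneq I$.

For a neighbour $j$ of $i$, let $\mathfrak l_i\subset\mathfrak l_{ij}$ be the simple rank one subalgebra generated by $\mathfrak n_{\pm i}$, viewed on the sphere $F_i$. It does not depend on $j$:

- If $r\ge3$, compare two neighbours $j,k$ inside $\mathfrak l_{ijk}$.
- If $r=2$, the type is $\tilde A_2$ or $\tilde G_2$. The root systems of the $\mathfrak l_{ij}$ are reduced, so $\mathfrak l_i$ is the Möbius algebra of the round sphere $F_i\subset V_i$.

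For general $J\subsetneq I$, let $\mathfrak l_J$ be the sum of the algebras of its components. We have compatible inclusions $\mathfrak l_{J'}\subset\mathfrak l_J$ for $J'\subset J$.

**Lemma 4.** *The algebra $\mathfrak g_J$ acts on $F_J$ and $V_J$ through $\mathfrak k_J$.*

*Proof.* By (F3) we need only consider the factor belonging to an isolated node $k\in J$. If $r=2$, then $\mathfrak k_k=\mathfrak{so}(V_k)$.

If $r\ge3$, take $i\in J$ and a neighbour $j\in I$ of $k$. Let $J'$ be the component of $k$ in $\{i,j,k\}\subsetneq I$. Since $|J'|\ge2$, the algebra $\mathfrak g_i$ acts on the factor $F_{J'}$ of $F_{ijk}$ through $\mathfrak k_{J'}$. It therefore acts on the factor $F_k$ of $F_{ik}$ through $\mathfrak k_k$. The $\mathfrak g_i$ generate $\mathfrak g_J$. ∎

Let $\mathfrak d$ be the Lie algebra of families $(D_i)_{i\in I}$ of degree zero derivations of the $\mathfrak l_i$ such that each pair $(D_i,D_j)$ extends to a derivation of $\mathfrak l_{ij}$. The involution $\theta$ splits it as
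$$\mathfrak d=\mathfrak m\oplus\mathfrak a.$$
Here $\mathfrak m$ is compact, and $\mathfrak a\cong\mathbb R^I$ is central with coordinates $\alpha_i$. The action of $\mathfrak h$ on the $\mathfrak l_{ij}$ gives a homomorphism $\mathfrak h\to\mathfrak m$.

Let $E_i\subset\mathfrak k_i$ be the image under $1+\theta$ of the positive part of $\mathfrak l_i$. Evaluation identifies $E_i$ with the tangent space of $F_i$ at the base point.

**Lemma 5.**

(a) *For $x\in\mathfrak n_i$ and $y\in\mathfrak n_{-i}$, the derivations induced by $[x,y]$ on the $\mathfrak l_j\subset\mathfrak l_{ij}$ form an element of $\mathfrak d$.*

(b) *For $\xi\in\mathfrak g_i$, let $e(\xi)\in E_i$ have the same value as $\xi$ at the base point. The derivations induced by $\xi-e(\xi)$ on the $\mathfrak l_j\subset\mathfrak l_{ij}$ form an element $y(\xi)\in\mathfrak m$.*

*Proof.* If $r\ge3$, the required derivation of $\mathfrak l_{jk}$ is obtained by restriction from $\mathfrak l_{ijk}$.

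Let $r=2$ and $|J|=2$. Then $\mathfrak g_J\to\mathfrak k_J$ is onto. For connected $J$, this is because isotropy representations of types $A_2$ and $G_2$ have no proper connected orbit equivalent subgroups [EH]. Disconnected $J$ occurs only in type $\tilde G_2$. There $F_J$ is $S^1\times S^1$ or $S^2\times S^2$, and no proper subalgebra of $\mathfrak k_J$ is transitive.

Fix an invariant inner product on $\mathfrak g$. Identify $\mathfrak k_J$ with the ideal of $\mathfrak g_J$ orthogonal to the kernel $\mathfrak z_J\subset\mathfrak h$. On each simple ideal the inner product is a multiple of the Killing form. Hence $E_i$ is identified with $\mathfrak g_i\cap\mathfrak h^\perp$, independently of $J\ni i$. It follows that $\xi-e(\xi)$ lies in $\mathfrak h$. So does the $\theta$-fixed part of $[x,y]$, which lies in $[E_i,E_i]$. Elements of $\mathfrak h$ define elements of $\mathfrak m$, and the other part of $[x,y]$ defines an element of $\mathfrak a$. ∎

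## 5. The loop algebra

Put $\mathfrak l^0=\mathfrak d$ and $\mathfrak l^{\pm1}=\bigoplus_i\mathfrak n_{\pm i}$. Set $[\mathfrak n_i,\mathfrak n_{-j}]=0$ for $i\ne j$, and use Lemma 5(a) for $i=j$. This defines a local Lie algebra in the sense of [K1], since the required identities can be checked in the $\mathfrak l_{ij}$.

Let $\mathfrak l=\bigoplus_h\mathfrak l^h$ be its minimal graded Lie algebra [K1]. It is generated by the local part, and no nonzero graded ideal meets that part trivially. The involution $\theta$ extends to $\mathfrak l$. By minimality, the subalgebra generated by the $\mathfrak n_{\pm j}$, $j\in J\subsetneq I$, is a central extension of $\mathfrak l_J$. It is perfect, so it equals $\mathfrak l_J$.

Let $\mathfrak l'$ be the ideal generated by $\mathfrak l^{\pm1}$, and let $\mathfrak l=\mathfrak k\oplus\mathfrak p$ be the $\theta$-decomposition. A prime on $\mathfrak k,\mathfrak p,\mathfrak m,\mathfrak a$ denotes intersection with $\mathfrak l'$. Let $\sigma$ be the conjugation of $\mathfrak l_{\mathbb C}$ over $\mathfrak l$, and put $\omega=\sigma\theta$.

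Define $H_i\in\mathfrak a\cap\mathfrak l_i$ by $\alpha_i(H_i)=2$. The matrix $(\alpha_j(H_i))$ is a generalized Cartan matrix with the given affine Coxeter diagram. So it is of affine type, and there is $\delta=\sum n_i\alpha_i$ with all $n_i>0$ and
$$\ker\delta=\operatorname{span}(H_i)=\mathfrak a'.$$

**Lemma 6.** *The algebra $\mathfrak l_{\mathbb C}$ is a Kac–Moody algebra modulo its centre. Its Cartan matrix has one component, or two exchanged by $\sigma$, and each component is affine. The Chevalley generators can be chosen with $\deg e_\beta\in\{0,1\}$ and $f_\beta=-\omega e_\beta$.*

*Proof.* Let $\mathfrak t\subset\mathfrak d_{\mathbb C}$ be the Cartan subalgebra spanned by $\mathfrak a$ and a maximal abelian subalgebra of $\mathfrak m$. Choose simple roots of $\mathfrak d_{\mathbb C}$ and call them *black*. Call the lowest weights of $\mathfrak l^1_{\mathbb C}$ *white*.

For $|J|\le2$, the algebra $\mathfrak d$ maps onto the degree zero part of $\mathfrak l_J$. Hence the white roots belonging to $J$, together with the black roots whose root vectors act nontrivially on $\mathfrak l_J$, form a simple system of $(\mathfrak l_J)_{\mathbb C}$. The root vectors of the other black roots commute with $\mathfrak l_J$.

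Moreover, $\omega$ is a compact conjugation on $\mathfrak d_{\mathbb C}$ and on each $(\mathfrak l_J)_{\mathbb C}$. Checking pairs of roots, we obtain elements $e_\beta$, $f_\beta=-\omega e_\beta$ and $h_\beta\in\mathfrak t$ satisfying the Chevalley relations of a generalized Cartan matrix $A$. Every component of $A$ contains a white node, because $\mathfrak d$ acts faithfully on $\mathfrak l^1$.

The black and white roots form a basis of $\mathfrak t^*$. They span by faithfulness. They are independent because arbitrary values assigned to them define compatible diagonal derivations of the $(\mathfrak l_J)_{\mathbb C}$, and hence an element of $\mathfrak t$.

The algebra $\mathfrak l_{\mathbb C}$ is generated by $\mathfrak t$ and the $e_\beta,f_\beta$. An ideal meeting $\mathfrak t$ trivially is graded and meets the local part trivially, so it is zero. Thus $\mathfrak l_{\mathbb C}$ is $\mathfrak g(A)$ modulo its centre [K2, Chapter 1].

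Extend $\delta$ by zero on $\mathfrak m$. Then
$$\delta(D)=\sum_i \frac{n_i}{\dim\mathfrak n_i}\operatorname{tr}(D|\mathfrak n_i).$$
So $\delta|_{\mathfrak t}$ is a nonnegative combination of simple roots, with positive white coefficients. It vanishes on $[\mathfrak d,\mathfrak d]$ and on $[\mathfrak n_i,\mathfrak n_{-i}]\subset\mathfrak m+\mathbb RH_i$, and hence on every $h_\beta$. Each component of $A$ thus has a nonzero nonnegative null vector. It is affine by [K2, Theorem 4.3].

Finally, $\mathfrak l_{ij}$ is simple for adjacent $i,j$, and $I$ is connected. So $\sigma$ permutes the components transitively. ∎

By the realization of graded affine algebras [K2, §§8.5–8.7], there are a compact semisimple Lie algebra $\mathfrak u$ and an automorphism $\zeta$ with $\zeta^\nu=1$ such that, with $\ell=\pi/\nu$,
$$\mathfrak l'_{\mathbb C}=\Big\{x(s)=\sum_{\text{finite}}x_he^{ihs}:\ x_h\in\mathfrak u_{\mathbb C},\ \ x(s+2\ell)=\zeta x(s)\Big\}.$$
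The degree is $h$, and $\omega$ is pointwise conjugation over $\mathfrak u$.

Let $z$ be multiplication by $e^{i\nu s}$. Each component of $\mathfrak l'_{\mathbb C}$ has no proper nonzero graded ideal [K2, Proposition 1.7]. By Schur's lemma, $\theta z\theta=bz^{-1}$ with $b$ scalar on each component. Commutation with $\omega$ gives $|b|=1$. Translating $s$ on one component, we arrange $b=1$.

Then $z$ preserves $\mathfrak l'$, and $\theta$ descends to $\mathfrak l'_{\mathbb C}/(z-1)\mathfrak l'_{\mathbb C}=\mathfrak u_{\mathbb C}$. So $(\theta x)(s)=\theta_0x(-s)$ for an involution $\theta_0$ of $\mathfrak u$. The map $\theta_1=\zeta\theta_0$ is also an involution. Thus $\mathfrak k'$ consists of the $\mathfrak u$-valued trigonometric polynomials with
$$x(-s)=\theta_0x(s),\qquad x(2\ell-s)=\theta_1x(s).\tag{1}$$

If there is one component, then $\mathfrak k=\mathfrak k'$. If there are two, then $\mathfrak k=\mathfrak k'\oplus\mathbb R\partial$. In that case $\mathfrak k'_{\mathbb C}$ projects isomorphically onto one component, on which $\partial$ acts as $d/ds$.

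Let $d\in\mathfrak a$ be the grading element. The reflections $Y\mapsto Y-\alpha_i(Y)H_i$ generate an affine reflection group $W$ on $\mathbb A=d+\mathfrak a'$, with alcove $C'=\{\alpha_i\ge0\}$. They permute the roots of $(\mathfrak l,\mathfrak a)$, and no root vanishes in the interior of $C'$. Hence every root not proportional to $\delta$ is $W$-conjugate to a multiple of some $\alpha_i$. We call such roots *real*.

## 6. Reduction to finitely many points

Define $\varphi(\xi)=e(\xi)+y(\xi)\in\mathfrak k$ for $\xi\in\mathfrak g_i$. By construction, $\xi$ and $\varphi(\xi)$ induce the same derivation of every $\mathfrak l_{ij}$, and hence of every $\mathfrak l_J$ with $i\in J\subsetneq I$.

Let $\hat{\mathfrak h}\subset\mathfrak k\oplus\mathfrak g$ be the graph of $\varphi|_{\mathfrak h}$. For nonempty $J\subset I$, let $\hat{\mathfrak g}_J$ be the subalgebra generated by the pairs $(\varphi\xi,\xi)$ with $\xi\in\mathfrak g_j$, $j\in J$. Put $\hat{\mathfrak g}_\emptyset=\hat{\mathfrak h}$ and $\hat{\mathfrak q}=\hat{\mathfrak g}_I$. Then:

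$(*)$ *If $(x,\xi)\in\hat{\mathfrak g}_J$ and $J\subset J'\subsetneq I$, then $x$ and $\xi$ induce the same derivation of $\mathfrak l_{J'}$.*

**Lemma 7.** *For $|J|\le2$, the projection $\hat{\mathfrak g}_J\to\mathfrak g_J$ is an isomorphism.*

*Proof.* It is onto. Suppose $r\ge3$ and $(x,0)\in\hat{\mathfrak g}_J$. By $(*)$, the element $x\in\mathfrak m+\mathfrak k_J$ centralizes every $\mathfrak l_{J\cup\{k\}}$. So $x$ lies in $\mathfrak m$ and acts trivially on every $\mathfrak l_k$, which means $x=0$.

If $r=2$ and $|J|=2$, write $\mathfrak g_J=\mathfrak k_J\oplus\mathfrak z_J$ as in Lemma 5. The inclusion $\mathfrak k_J\subset\mathfrak k$ and the map $\mathfrak z_J\to\mathfrak m$ have commuting images, so they define a homomorphism $\mathfrak g_J\to\mathfrak k$. It agrees with $\varphi$ on the $E_j$, on $\mathfrak z_J$, and on $\mathfrak h\cap\mathfrak k_J=\sum_{j\in J}[E_j,E_j]$. Its graph is therefore $\hat{\mathfrak g}_J$. Smaller $J$ follow by restriction. ∎

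**Lemma 8.** *The projection $\hat{\mathfrak q}/\hat{\mathfrak h}\to\mathfrak k/\mathfrak m$ is bijective.*

*Proof.* First we show that $\mathfrak l^+=\bigoplus_{h>0}\mathfrak l^h$ is presented by the generators $\mathfrak l^1$ and the relations of the $\mathfrak l_J^+$, $|J|\le2$. Let $\tilde{\mathfrak n}$ be the algebra so presented, and let $\mathfrak d^+$ be generated by the black $e_\beta$. Then $\mathfrak d^+\ltimes\tilde{\mathfrak n}_{\mathbb C}$ is generated by all the $e_\beta$. They satisfy the Serre relations, since each relation involves only two nodes. By the Gabber–Kac theorem [K2, Theorem 9.11], these relations present $\mathfrak d^+\ltimes\mathfrak l^+_{\mathbb C}$. Hence $\tilde{\mathfrak n}=\mathfrak l^+$.

Put $\Phi_0=\hat{\mathfrak h}$. Let $\Phi_1$ be spanned by the elements of the $\hat{\mathfrak g}_i$ whose first component has no term of degree greater than one. Put $\Phi_{h+1}=\Phi_h+[\Phi_1,\Phi_h]$. This is a Lie algebra filtration, and
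$$\mathrm{gr}^+=\bigoplus_{h>0}\Phi_h/\Phi_{h-1}$$
is generated in degree one. Taking the degree $h$ term of the first component gives a surjective homomorphism $\pi:\mathrm{gr}^+\to\mathfrak l^+$, which is bijective in degree one.

Make the same construction inside $\hat{\mathfrak g}_J$, for $|J|\le2$. By Lemma 7, $\dim\hat{\mathfrak g}_J/\hat{\mathfrak h}=\dim F_J=\dim\mathfrak l_J^+$. So that filtration exhausts $\hat{\mathfrak g}_J$, and its positive graded algebra is $\mathfrak l_J^+$.

It follows that $\bigcup\Phi_h=\hat{\mathfrak q}$, and that the relations of all the $\mathfrak l_J^+$, $|J|\le2$, hold in $\mathrm{gr}^+$. The presentation of $\mathfrak l^+$ now gives an inverse of $\pi$. Since $\mathfrak k/\mathfrak m$, filtered by degree, has graded space $\mathfrak l^+$, the lemma follows. ∎

The next lemma uses the compactness of $G$.

**Lemma 9.** *We have $\hat{\mathfrak q}\subset\mathfrak k'\oplus\mathfrak g$. There are points $0=s_0<\dots<s_{k+1}=\ell$ such that $(x,0)\in\hat{\mathfrak q}$ for every $x\in\mathfrak k'$ vanishing at all $s_j$.*

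*Proof.* Let $\mathfrak b$ be the projection of $\hat{\mathfrak q}$ to $\mathfrak k$, and put $\mathfrak i=\{x\in\mathfrak k':(x,0)\in\hat{\mathfrak q}\}$. By Lemma 8, $\mathfrak b+\mathfrak m=\mathfrak k$. So $\mathfrak i$ is a subalgebra of finite codimension in $\mathfrak k'$, normalized by $\mathfrak b$.

*Step 1: $\mathfrak i\supset f(c)\mathfrak k'$ for some real polynomial $f\ne0$, where $c=z+z^{-1}$.*

The Lie algebra $\mathfrak k'$ is a finitely generated module over $R=\mathbb R[c]$, and its bracket is $R$-bilinear. Choose module generators $x_a$. The space $V=\{g\in R:gx_a\in\mathfrak i\text{ for all }a\}$ has finite codimension. So does the span $V^2$ of its products.

If a functional $\lambda$ on $R$ kills $V^2$, then the map $V\to(R/V)^*$, $g\mapsto\lambda(g\,\cdot)$, has nonzero kernel. So $\lambda$ kills a nonzero ideal. Intersecting over a basis of such $\lambda$, we find a nonzero ideal $f_1R\subset V^2$. Thus $f_1[\mathfrak k',\mathfrak k']\subset\mathfrak i$.

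For $-2<c_0<2$, evaluation identifies $\mathfrak k'/(c-c_0)\mathfrak k'$ with the perfect algebra $\mathfrak u$. Hence $\mathfrak k'/[\mathfrak k',\mathfrak k']$ is a torsion module, killed by some $f_2\ne0$. Take $f=f_1f_2$.

*Step 2: $\mathfrak b\subset\mathfrak k'$.*

Otherwise there are two components, and $\mathfrak b$ contains $\partial+x$ for some $x\in\mathfrak k'$. Let $\mathfrak j$ be the largest ideal of $\mathfrak k'$ contained in $\mathfrak i$. It is nonzero by Step 1. The space $\mathfrak j+[\partial+x,\mathfrak j]$ is another ideal inside $\mathfrak i$. So $\mathfrak j$ is $\partial$-invariant, hence graded, hence equal to $\mathfrak k'$. Lemma 8 then gives $E_i\oplus0\subset\hat{\mathfrak g}_i$, contradicting Lemma 7.

Consequently $\mathfrak b+\mathfrak m'=\mathfrak k'$. From now on let $\mathfrak j$ be the largest $\mathfrak m'$-invariant subspace of $\mathfrak i$. It is an ideal of $\mathfrak k'$, because $[\mathfrak k',\mathfrak j]$ is $\mathfrak m'$-invariant and lies in $[\mathfrak b,\mathfrak i]+\mathfrak j\subset\mathfrak i$.

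*Step 3: a uniform bound.*

Elements of $\hat{\mathfrak g}_i$ act locally finitely on $\mathfrak l\oplus\mathfrak g$, since $\alpha_i$-strings of roots are finite. Their exponentials generate a group $\Gamma$ of automorphisms. This group preserves $\hat{\mathfrak q}$ and commutes with $\theta$. It is isometric for the invariant $L^2$ norm on $\mathfrak k'$ and an invariant norm on $\mathfrak g$.

Since $G_i^0$ is transitive on the unit sphere of $\mathfrak p_i$, some element of $\Gamma$ sends $H_i$ to $-H_i$ and fixes $\ker\alpha_i\subset\mathfrak a$. So every element of $W$ is induced by $\Gamma$.

Each $x\in E_i$ has a lift $(x+y,\xi)\in\hat{\mathfrak g}_i$ with $y\in\mathfrak m'$ and $|y|+|\xi|\le C_0|x|$. Applying $\Gamma$, we get such lifts in $\hat{\mathfrak q}$, with the same $C_0$, for all $x\in(1+\theta)\mathfrak l_\alpha$ and all real roots $\alpha$.

Let $\lambda$ be a functional on $\mathfrak k'$ that kills $\mathfrak i$. Then $\lambda(x+y)$ is a linear function of $\xi$. As $\mathfrak g$ and $\mathfrak m'$ are finite dimensional, we get
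$$|\lambda(x)|\le C_\lambda|x|\qquad\text{for all }x\in(1+\theta)\mathfrak l_\alpha\text{ and all real }\alpha.\tag{2}$$

*Step 4: conclusion.*

Let $\psi$ be the real monic polynomial with simple roots whose roots are $\pm1$ and the zeros of $f(z+z^{-1})$ on the unit circle. Let $e$ lie in a real root space. The sequence
$$a\longmapsto\lambda\big((1+\theta)z^ae\big),\qquad a\in\mathbb Z,$$
is bounded by (2). By Step 1 it is killed by $f(T+T^{-1})$, where $T$ is the shift. A bounded two-sided solution of this recurrence is a combination of sequences $w^a$, where $w$ is a characteristic root with $|w|=1$. So it is killed by $\psi(T)$.

This holds for every $\lambda$, so $(1+\theta)\psi(z)z^a\mathfrak l_\alpha\subset\mathfrak i$ for real $\alpha$. These spaces are $\mathfrak m'$-invariant and therefore lie in $\mathfrak j$.

The space
$$\mathfrak s=\{x\in\mathfrak l':(1+\theta)\psi(z)z^ax\in\mathfrak j\text{ for all }a\}$$
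is thus $\operatorname{ad}\mathfrak k'$-invariant and contains all real root spaces. For $e,e'\in\mathfrak n_i$ it contains $[\theta e,e']=[e+\theta e,e']-[e,e']$. These elements span the degree zero part of $\mathfrak l'$. The identity $[e,x]=[e+\theta e,x]-[\theta e,x]$ and induction on $|\deg x|$ now give $\mathfrak s=\mathfrak l'$.

Write the roots of $\psi$ as $e^{\pm i\nu s_j}$ with $0=s_0<\dots<s_{k+1}=\ell$. If $x\in\mathfrak k'$ vanishes at the $s_j$, then by (1) it vanishes wherever $\psi(e^{i\nu s})$ does. So $x\in\psi(z)\mathfrak l'$, and $x=\frac12(1+\theta)x\in\mathfrak j\subset\mathfrak i$. ∎

## 7. End of the proof of Theorem A

### The symmetric space

Let $U$ be the simply connected group with Lie algebra $\mathfrak u$, and let $U_0,U_1$ be the connected fixed groups of $\theta_0,\theta_1$. The group $K=U_0\times U^k\times U_1$ acts on $S=U^{k+1}$ by
$$(u_0,\dots,u_{k+1})\cdot(g_j)_{j=0}^k=(u_jg_ju_{j+1}^{-1})_{j=0}^k.$$
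Actions of this kind appear in [Ko]. Put $\ell_j=s_{j+1}-s_j$, and give the $j$-th factor of $S$ the negative Killing form divided by $\ell_j$. By trigonometric interpolation, evaluation at the $s_j$ maps $\mathfrak k'$ onto $\operatorname{Lie}K$.

For $Y\in\mathbb A$ put $X=i(Y-d)\in\mathfrak u$ and $g(Y)=(\exp\ell_jX)_j$. Consider the curves $x(s)=\operatorname{Ad}(\exp(-sX))x(0)$ in $\mathfrak u$ with
$$\theta_0x(0)=\varepsilon x(0),\qquad\theta_1x(\ell)=\varepsilon x(\ell),\qquad\varepsilon=\pm1.$$
Differentiating the action shows:

- for $\varepsilon=1$, the tuples $(x(s_j))$ form the isotropy algebra at $g(Y)$;
- for $\varepsilon=-1$, the right translates of the tuples $(\ell_jx(s_j))$ form the normal space of the orbit at $g(Y)$.

Since $\theta_0X=\theta_1X=-X$, these curves satisfy $x(s+2\ell)=\zeta x(s)$. Also, the equation $x'=-[X,x]$ means $[Y,x]=0$. So the two spaces of curves are exactly the centralizers of $Y$ in $\mathfrak k'$ and in $i\mathfrak p'$.

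The normal space thus always contains $i\mathfrak a'$, with equality at $Y=d$. The exponential image of a normal space meets every orbit, so $g(\mathbb A)$ is a flat section. Its singular points are the images of the root hyperplanes. Hence $g(C')$ is a chamber.

On the face $J$ of this chamber, the isotropy algebra is $\mathfrak m'+\mathfrak k_J$. The slice representation is $\mathfrak p_J$ plus a trivial summand. In particular, $C'$ and $C$ have the same dihedral angles. After rescaling $S$ they are isometric.

### The group

Let $\mathfrak q\subset\operatorname{Lie}K\oplus\mathfrak g$ be the image of $\hat{\mathfrak q}$. Let $Q\subset K\times G$ be the corresponding connected subgroup, and $\rho:Q\to G$ the projection.

We claim that $Q$ is compact. The centre of $\mathfrak g_i$ is spanned by elements $\xi$ with $\exp\xi=1$. For these, $(*)$ shows that $\exp\operatorname{ad}\varphi(\xi)$ is trivial on every $\mathfrak l_{ij}$, and hence on $\mathfrak l'$. So $\exp\varphi(\xi)(s)$ lies in the finite centre of $U$. It follows that each $\hat{\mathfrak g}_i$ generates a compact subgroup of $K\times G$. Finitely many compact connected subgroups of a compact Lie group generate a closed subgroup, which proves the claim.

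We have $\mathfrak b+\mathfrak m'=\mathfrak k'$, and $\mathfrak m'$ fixes the section. So $Q$ and $K$ have the same orbits on $S$. Let $Q_J$ be the isotropy group in $Q$ of the face $J$. By Lemma 9, its Lie algebra is isomorphic to
$$\{(x,\xi)\in\hat{\mathfrak q}:x\in\mathfrak m'+\mathfrak k_J\}.$$
By Lemma 8 this algebra has dimension $\dim\mathfrak h+\dim F_J=\dim\mathfrak g_J$. It contains $\hat{\mathfrak g}_J$, which maps onto $\mathfrak g_J$. So it equals $\hat{\mathfrak g}_J$, and $\rho:Q_J^0\to G_J^0$ is a covering.

By $(*)$, this covering matches the slice representations and their Weyl chambers. In particular, $Q_J^0\cap Q_\emptyset$ is the full preimage of $G_J^0\cap H$ in $Q_J^0$. Applying (F2) to both actions gives $\rho(Q_\emptyset)=H$. Since $Q_J=Q_J^0Q_\emptyset$ and $G_J=G_J^0H$, we get
$$\rho(Q_J)=G_J,\qquad \ker\rho\cap Q_J=\ker\rho\cap Q_\emptyset=:Z.$$
The groups $Q_J$ normalize $Z$ and generate $Q$. So $Z$ is normal in $Q$. It lies in the principal isotropy group and therefore acts trivially on $S$.

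Replace $Q$ by $Q/Z$. Then $\ker\rho$ acts freely on $S$, and $\rho:Q_J\to G_J$ is an isomorphism. The slice representations agree on the whole of these groups, because they agree on the identity components and the principal isotropy group fixes a section pointwise.

Thus $G\times_QS$ is a hyperpolar $G$-manifold with the same chamber, isotropy groups and slice representations as $M$. By [GZ, Theorem A] it is equivariantly diffeomorphic to $M$. It is a biquotient of $G\times U^{k+1}$, and its quotient metric is nonnegatively curved by O'Neill's formula. ∎
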